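\documentclass[11pt]{article}
\usepackage[a4paper,margin=2.6cm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cL}{\mathcal L}
\newcommand{\cV}{\mathcal V}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\sX}{\mathsf X}
\newcommand{\sY}{\mathsf Y}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sW}{\mathsf W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{Asymptotic stability of cubic--quintic solitons on the line
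at all frequencies outside a discrete set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the solitons of the one-dimensional focusing--focusing cubic--quintic
Schr\"odinger equation are asymptotically stable in the energy space, without symmetry
assumption, at every frequency outside a discrete set. This was known for small
frequencies and even perturbations. As the frequency grows, the internal mode is damped
through a Fermi golden rule of arbitrarily high order. We verify this rule at every order,
by continuing its coefficient analytically to the integrable limit and computing its
derivative there in closed form. No spectral hypothesis and no numerical computation is used.
\end{abstract}

\section{Introduction}

The equation
\begin{equation}\label{nls}
i\psi_t+\psi_{xx}+|\psi|^2\psi+|\psi|^4\psi=0,\qquad \psi(0)=\psi_0\in H^1(\R),
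\end{equation}
has the standing waves $e^{i\omega t}\phi_\omega(x)$, $\omega>0$, where
\[
\phi_\omega(x)=\sqrt\omega\,Q_\omega(\sqrt\omega\,x),\qquad
Q_\omega(x)=\frac{2}{\sqrt{1+a_\omega\cosh 2x}},\qquad a_\omega=\sqrt{1+\tfrac{16}3\omega},
\]
and $Q_\omega''-Q_\omega+Q_\omega^3+\omega Q_\omega^5=0$.

\paragraph{Previous results.}
The linearization of \eqref{nls} at a soliton has an internal mode \cite{PKA}, so asymptotic
stability can only come from nonlinear damping. Martel \cite{M2} proved that if $\omega_0$
is \emph{sufficiently small} and $\psi_0$ is \emph{even} and $H^1$-close to $\phi_{\omega_0}$,
then $e^{-i\gamma(t)}\psi(t)\to\phi_{\omega_+}$ locally uniformly, for some $\gamma(t)$ and
$\omega_+$. To our knowledge this is the best known result for \eqref{nls}. Rialland \cite{Ri}
extended it to other perturbations of the cubic equation, again for small frequencies and even
data.

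For the pure power $|\psi|^{p-1}\psi$ and even data, Cuccagna and Maeda treated
$0<|p-3|\ll1$ in \cite{CM1}. In \cite{CM2}, assuming that the internal eigenvalue is monotone
in $p$, they treated generic $p$ in the range where the Fermi golden rule has order three. At
order four they assume the rule and conjecture that it holds generically. The results without
symmetry in \cite{M1,CG,Li} concern equations with no internal mode.

\paragraph{The new result.}
We remove the evenness assumption, and replace small frequencies by all frequencies outside
a discrete set.

\begin{theorem}\label{main}
There is a set $\cE\subset(0,\infty)$, with $\cE\cap(0,L]$ finite for every $L>0$, such that
the following holds. Let $\omega_0\in(0,\infty)\setminus\cE$ and $\eps_0>0$. There is
$\delta>0$ such that for every $\psi_0\in H^1(\R)$ with
$\|\psi_0-\phi_{\omega_0}\|_{H^1}<\delta$, there exist $\omega_+>0$ and $\beta_+\in\R$ with
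$|\omega_+-\omega_0|+|\beta_+|\le\eps_0$, and $C^1$ functions $\gamma,y:[0,\infty)\to\R$,
such that the solution of \eqref{nls} satisfies, as $t\to+\infty$,
\[
e^{-i\gamma(t)}\psi(t,x+y(t))\longrightarrow e^{i\beta_+x}\phi_{\omega_+}(x)
\quad\text{uniformly on compact sets},
\]
and $\dot\gamma\to\omega_++\beta_+^2$, $\dot y\to2\beta_+$. If $\psi_0$ is even, one can take
$y\equiv0$ and $\beta_+=0$.
\end{theorem}

Since $\cE$ does not accumulate at $0$, this contains the theorem of \cite{M2}. The set $\cE$
is defined in \eqref{defE}. We make no claim for $\omega_0\in\cE$.

The proof has three parts.
\begin{enumerate}
\item Theorem~\ref{spec} describes the real spectrum for \emph{every} $\omega>0$. There is
exactly one internal mode, no threshold resonance and no embedded eigenvalue. The rescaled
internal eigenvalue $\lambda(\omega)$ decreases from $1$ to $0$. So the order of the Fermi
golden rule, which is the least $N$ with $N\lambda>1$, takes every value $N\ge2$.
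\item Theorem~\ref{fgr} shows that for \emph{every} $N$ the coefficient $\Gamma_N(\omega)$
of the rule has only finitely many zeros. This is the main new point.
\item Sections~\ref{s:prep} and~\ref{s:dyn} treat the dynamics for arbitrary $N$, without
symmetry.
\end{enumerate}

\paragraph{Borrowed ideas.}
The first part starts from a conjugation identity of \cite{CGNT,M1}. In the second, using
analyticity to get generic non-vanishing is an idea found in \cite{CM1,CM2}. Our computation
at $\omega=0$ uses squared eigenfunctions \cite{Ka}, in the spirit of the work on the
non-persistence of sine-Gordon breathers \cite{BMW,De}. The third part combines the virial
estimate of Kowalczyk, Martel and Mu\~noz \cite{KMM}, the damping functional of \cite{KM,M2},
and the refined profiles and cut-off smoothing argument of Cuccagna and Maeda
\cite{CM0,CM1,CM2}. We prove all the estimates we need.

\paragraph{Notation and quoted results.}
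For $\omega\ge0$ write $Q=Q_\omega$ and $P=\frac\omega3Q^4$, and set
\begin{align*}
L_+&=-\partial^2+1-3Q^2-5\omega Q^4,& M_+&=-\partial^2+1+P,& S&=Q\,\partial\,Q^{-1},\\
L_-&=-\partial^2+1-Q^2-\omega Q^4=S^*S,& M_-&=-\partial^2+1-3P,& S^*&=-Q^{-1}\partial\,Q.
\end{align*}
We use the following facts without proof.
\begin{itemize}
\item[(F1)] Equation \eqref{nls} is locally well posed in $H^1$ and conserves
$\cM(\psi)=\int|\psi|^2$ and $\cP(\psi)=\Im\int\bar\psi\psi_x$ \cite{Ca}. Every soliton is
orbitally stable \cite{Oh,We}: given $\omega_0,\eps>0$, if
$\|\psi_0-\phi_{\omega_0}\|_{H^1}$ is small enough, then $\psi$ is global and
$\sup_t\inf_{\gamma,y}\|e^{-i\gamma}\psi(t,\cdot+y)-\phi_{\omega_0}\|_{H^1}<\eps$.
\item[(F2)] $S^2L_+L_-=M_+M_-S^2$ and $L_-L_+(S^*)^2=(S^*)^2M_-M_+$ for all $\omega>0$
\cite[Lemma~1]{M2}, hence also for $\omega=0$.
\item[(F3)] Let $K(s)$ be a meromorphic family of compact operators on a Banach space, for $s$
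in a disc, with polar parts of finite rank. If $I-K(s)$ is invertible for one $s$, then
$(I-K(s))^{-1}$ is meromorphic \cite[Theorem~XIII.13]{RS}.
\end{itemize}
Let $X_s$ be the space of even continuous functions $u:\R\to\C$ with
$\sup e^{-s|x|}|u(x)|<\infty$. Put $R_\kappa h=\frac1{2\kappa}e^{-\kappa|\cdot|}*h$. The dot
product on $\C^2$ is bilinear, $\sigma_3=\diag(1,-1)$, and $\sigma_1$ exchanges the two
components. The components of a vector $F$ are $F^{(1)},F^{(2)}$. Finally,
\[
\cL(\tau)=-\partial^2+1-\tau\sigma_3-\cV,\qquad
\cV=\begin{pmatrix}2Q^2+3\omega Q^4&Q^2+2\omega Q^4\\ Q^2+2\omega Q^4&2Q^2+3\omega Q^4\end{pmatrix}.
\]
For $U=(u,v)$, the equation $\cL(\tau)U=0$ says that $V_1=u+v$ and $V_2=u-v$ satisfy
\begin{equation}\label{Vsys}
L_+V_1=\tau V_2,\qquad L_-V_2=\tau V_1.
\end{equation}

\section{The spectrum at every frequency}

\begin{theorem}\label{spec}
\emph{(a)} If $\omega\ge0$ and $\tau>1$, then $\cL(\tau)U=0$ has no nonzero $L^2$ solution.

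\emph{(b)} For each $\omega>0$ there is exactly one $\tau\in(0,1]$ for which $\cL(\tau)U=0$
has a nonzero bounded solution. This value $\lambda(\omega)$ lies in $(0,1)$. The bounded
solutions are the multiples of a real, even, exponentially decaying $U_1=(u_1,v_1)$, and
$\int(u_1^2-v_1^2)>0$.

\emph{(c)} The function $\lambda$ extends analytically to a neighbourhood of $[0,\infty)$,
with $\lambda(0)=1$, $\lambda'(0)=0$, $\lambda'<0$ on $(0,\infty)$, and $\lambda\to0$ as
$\omega\to\infty$. One can normalize $U_1$ so that, for each $\nu\in(0,\frac14)$, it is
analytic near $[0,\infty)$ with values in $X_\nu\times X_{-1/2}$, and
$U_1=\sqrt2\,(\tanh^2x,-\sech^2x)$ at $\omega=0$.
\end{theorem}

\begin{proof}
\emph{Step 1: conjugation.} For the systems below, the derivatives of a bounded solution are
bounded, and those of an $L^2$ solution are in $L^2$. Let $\tau>0$. By (F2), if $(V_1,V_2)$
solves \eqref{Vsys}, then $W_2=S^2V_2$ and $W_1=\tau^{-1}M_-W_2$ solve
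\begin{equation}\label{Wsys}
M_+W_1=\tau W_2,\qquad M_-W_2=\tau W_1.
\end{equation}
This map is injective: if $S^2V_2=0$, then $V_2\in\operatorname{span}(Q,xQ)$, so
$\tau^2V_2=L_+L_-V_2=0$. Conversely,
\begin{equation}\label{back}
V_1=(S^*)^2W_1,\qquad V_2=\tau^{-1}L_+V_1
\end{equation}
maps solutions of \eqref{Wsys} to solutions of \eqref{Vsys}. It is injective on bounded
solutions, because $\ker(S^*)^2=\operatorname{span}(1/Q,x/Q)$. So it suffices to study
\eqref{Wsys}. With $W_1=Z_1-Z_2$ and $W_2=Z_1+Z_2$, it reads
\begin{equation}\label{Zsys}
(-\partial^2+1-\tau)Z_1=P(Z_1+2Z_2),\qquad(-\partial^2+1+\tau)Z_2=P(2Z_1+Z_2).
\end{equation}
The potential is uniformly small:
\begin{equation}\label{Pb}
0\le P=\frac{a_\omega^2-1}{(1+a_\omega\cosh2x)^2}<\sech^22x,\qquad
\int P\le1,\qquad\int_0^\infty xP\,dx\le\frac{\ln2}4<\frac15 .
\end{equation}
Also $\partial_\omega P>0$, and $P\to\sech^22x$ as $\omega\to\infty$.

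For $\tau\ge0$, the operator $R_{\sqrt{1+\tau}}P$ has norm at most $\frac12$ on $L^\infty$.
For bounded functions, the second equation in \eqref{Zsys} is therefore equivalent to
\begin{equation}\label{Z2}
Z_2=2\sum_{j\ge1}(R_{\sqrt{1+\tau}}P)^jZ_1.
\end{equation}
Thus $Z_1+2Z_2=B_\tau Z_1$, where $B_\tau$ preserves positivity and parity and has norm at
most $5$ on $L^\infty$.

\emph{Step 2: $\tau>1$.} Let $k=\sqrt{\tau-1}$. An $L^2$ solution satisfies
\[
Z_1(x)=-\int_x^\infty\frac{\sin k(s-x)}k\,(PB_\tau Z_1)(s)\,ds .
\]
Hence $|Z_1(x)|\le\frac{5\ln2}4\|Z_1\|_\infty$ for $x\ge0$, and likewise for $x\le0$. So
$Z=0$. This proves (a).

\emph{Step 3: $0\le\tau\le1$.} Write $\tau=1-\alpha^2$ with $0\le\alpha\le1$. Let $G_\alpha$
be the operator with kernel $\frac12\int_{|x-s|}^{|x|+|s|}e^{-\alpha t}dt$. It is the Green
operator of $-\partial^2+\alpha^2$ with a Dirichlet condition at $0$. The kernel vanishes if
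$xs\le0$ and lies in $[0,|s|]$. By \eqref{Pb}, $G_\alpha PB_\tau$ has norm at most
$\frac{5\ln2}4<1$ on $L^\infty$. A bounded solution of \eqref{Zsys} satisfies
$Z_1=Z_1(0)e^{-\alpha|x|}+G_\alpha PB_\tau Z_1$. It is therefore a multiple of $Y=(Y_1,Y_2)$,
where
\[
Y_1=\sum_{j\ge0}(G_\alpha PB_\tau)^je^{-\alpha|x|}
\]
and $Y_2$ is given by \eqref{Z2}. These functions are even and bounded uniformly in
$(\alpha,\omega)$, with $Y_1\ge e^{-\alpha|x|}$, $Y_1(0)=1$ and $Y_2\ge0$. They satisfy
\begin{equation}\label{Ysys}
\begin{aligned}
(-\partial^2+\alpha^2)Y_1-P(Y_1+2Y_2)&=\Delta\,\delta_0,\\
(-\partial^2+2-\alpha^2)Y_2-P(2Y_1+Y_2)&=0,
\end{aligned}
\qquad \Delta(\alpha,\omega)=2\alpha-\int e^{-\alpha|x|}P(Y_1+2Y_2).
\end{equation}
So a nonzero bounded solution exists if and only if $\Delta=0$.

By the Neumann series, $Y\in X_0^2$ and $\Delta$ are analytic in $(\alpha,\omega)$ near every
point with $0<\alpha\le1$, $\omega\ge0$. They are also analytic near $(0,0)$ if we take
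$Y\in X_\nu^2$. Indeed, there $|P|\lesssim|\omega|e^{-4|x|}$, and the kernel of $G_\alpha$ is
bounded by $|s|e^{|\alpha|(|x|+|s|)}$.

\emph{Step 4: zeros of $\Delta$.} Let $\omega>0$. For small $\alpha\ge0$ we have
$\Delta\le2\alpha-\int e^{-2\alpha|x|}P<0$. The function $\theta=(\sech2x)^{1/2}$ satisfies
$M_-\theta=3(\sech^22x-P)\theta>0$. At $\alpha=1$, \eqref{Ysys} gives
$M_-(Y_1+Y_2)=\Delta\delta_0$, so $\Delta(1,\omega)=\int(Y_1+Y_2)M_-\theta>0$.

At a zero $\alpha\in(0,1)$ of $\Delta$, the function $Y$ is smooth and decays exponentially.
Differentiate \eqref{Ysys} in $\alpha$ or $\omega$, and pair with $Y$. With $W_1=Y_1-Y_2$ and
$W_2=Y_1+Y_2$ we get
\[
\partial_\alpha\Delta=2\alpha\int W_1W_2=\frac{2\alpha}\tau\int W_1M_+W_1>0,\qquad
\partial_\omega\Delta=-\int\partial_\omega P\,(Y_1^2+4Y_1Y_2+Y_2^2)<0 .
\]
So there is exactly one zero $\alpha(\omega)$. It is analytic, and $\alpha'>0$. Put
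$\lambda=1-\alpha(\omega)^2$, define $V_1,V_2$ by \eqref{back}, and set
$U_1=2^{-1/2}(V_1+V_2,V_1-V_2)$. Then
\begin{equation}\label{U1int}
U_1=\diag(R_{\sqrt{1-\lambda}},R_{\sqrt{1+\lambda}})\cV U_1,
\end{equation}
which gives exponential decay. Moreover
$\int(u_1^2-v_1^2)=2\int V_1V_2=2\lambda^{-1}\|SV_2\|_2^2$. This is positive, since
$S^*SV_2=\lambda V_1\neq0$. This proves (b).

\emph{Step 5: the two ends.} As $\omega\to0$ we have $\alpha(\omega)\lesssim\int P\to0$, and
$\Delta(\alpha,0)=2\alpha$. By the implicit function theorem, $\alpha$ is analytic at $0$ with
$\alpha(0)=0$. Hence $\lambda(0)=1$ and $\lambda'(0)=0$. By \eqref{Zsys}, the $x$-derivatives
of $Y$ are analytic with the same weight as $Y$. So $U_1$ is analytic in $X_\nu^2$, and the
second row of \eqref{U1int} shows that $v_1$ is analytic in $X_{-1/2}$. At $\omega=0$ we have
$Y=(1,0)$, so $V_1=1-2\sech^2x$ and $V_2=1$.

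Finally, \eqref{Wsys} gives $\lambda^2\int W_2M_+^{-1}\theta=\int W_2M_-\theta$. The right side
tends to $0$ as $\omega\to\infty$. On the left, $W_2\ge e^{-|x|}$, and
$M_+^{-1}\theta\ge R_{\sqrt2}\,\theta$ by the maximum principle. Hence $\lambda\to0$.
\end{proof}

Define $0=\Omega_1<\Omega_2<\cdots$ by $\lambda(\Omega_n)=1/n$. Then $\Omega_n\to\infty$, and
\[
(N-1)\lambda(\omega)<1<N\lambda(\omega)\qquad\text{for }\omega\in(\Omega_{N-1},\Omega_N).
\]

\section{The Fermi golden rule at every order}

\subsection{Definition of the coefficient}

Fix $N\ge2$ and put $\nu=1/(4N)$. Let $z$ be a complex variable, let $D=z\partial_z$, and let
$[z^n]$ denote the coefficient of $z^n$. We solve
\begin{equation}\label{hol}
(-\partial^2+1-\lambda D)u=u^2v+\omega u^3v^2,\qquad
(-\partial^2+1+\lambda D)v=v^2u+\omega v^3u^2
\end{equation}
modulo $z^{N+1}$, with $(u,v)=\sum_{n=0}^Nz^nU_n$. Here $U_n=(u_n,v_n)$, $U_0=(Q,Q)$, and
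$U_1$ is given by Theorem~\ref{spec}. The equations of order $0$ and $1$ hold. The equation of
order $n\ge2$ is
\[
\cL(n\lambda)U_n=F_n,
\]
where $F_n$ is the coefficient of $z^n$ in the right side of \eqref{hol} evaluated at
$\sum_{j<n}z^jU_j$.

Call $\omega\ge0$ \emph{regular} if $\omega\notin\{\Omega_2,\dots,\Omega_N\}$. For $2\le n\le N$
put
\[
\kappa_n=\begin{cases}\sqrt{1-n\lambda},&\omega>\Omega_n,\\
i\sqrt{n\lambda-1},&\omega<\Omega_n,\end{cases}
\qquad\cR_n=\diag(R_{\kappa_n},R_{\sqrt{1+n\lambda}}).
\]
Let $\mathcal X_n=X_{n\nu}\times X_{n\nu-1/2}$. The map $\kappa\mapsto R_\kappa$, with values in
the bounded operators $X_{-1/4}\to X_\nu$, is analytic on $\{\Re\kappa>-\nu\}$ except for a
simple pole of rank one at $0$. Thus $\cR_n$ maps $(X_{n\nu-1/2})^2$ into $\mathcal X_n$. The
operator $\cR_n\cV$ maps $\mathcal X_n$ into $X_\nu\times X_{-1/2}$ and gains a derivative, so
it is compact on $\mathcal X_n$.

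For regular $\omega$, \emph{the operator $I-\cR_n\cV$ is invertible on $\mathcal X_n$.} Indeed,
let $U=(u,v)=\cR_n\cV U$. Then $U$ is a bounded solution of $\cL(n\lambda)U=0$. If
$n\lambda<1$, then $U=0$ by Theorem~\ref{spec}(b). If $n\lambda>1$, write $\kappa_n=ik$. Up to
exponentially small terms, $U=(c_0e^{-ikx},0)$ as $x\to+\infty$. Since $\cV$ is real and
symmetric, $\Im(\bar uu'+\bar vv')$ is constant. It vanishes at $x=0$ and tends to $-k|c_0|^2$.
So $c_0=0$, and $U=0$ by Theorem~\ref{spec}(a).

Every monomial in $F_n$ contains a factor $v_j$, and its indices sum to $n$. Hence, if
$U_j\in\mathcal X_j$ for $j<n$, then $F_n\in(X_{n\nu-1/2})^2$. For regular $\omega$ we can
therefore define $U_n\in\mathcal X_n$ inductively by
\begin{equation}\label{Un}
U_n=\cR_n(F_n+\cV U_n),\qquad2\le n\le N.
\end{equation}
For regular $\omega\in[0,\Omega_N)$ we set
\[
\Gamma_N(\omega)=\int\cosh(\kappa_Nx)\,H(x)\,dx,\qquad H=(F_N+\cV U_N)^{(1)}\in X_{-1/4}.
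\]
All these objects are analytic in $\omega$ near each such point, including $\omega=0$. By
\eqref{Un},
\begin{equation}\label{tail}
u_N(x)=\frac{\Gamma_N}{2\kappa_N}e^{-\kappa_Nx}
-\int_x^\infty\frac{\sinh\kappa_N(s-x)}{\kappa_N}H(s)\,ds .
\end{equation}
So $\Gamma_N$ measures the wave radiated by the $N$th harmonic.

Let $g=(I-\cR_N\cV)^{-1}(\cosh\kappa_Nx,0)$. Then $g$ is bounded, and
\begin{equation}\label{gdef}
\cL(N\lambda)g=0,\qquad
\Gamma_N=\int(g-\cR_N\cV g)\cdot(F_N+\cV U_N)=\int g\cdot F_N .
\end{equation}
The last equality follows from \eqref{Un} and the symmetry of $\cR_N$ and $\cV$.

\begin{theorem}\label{fgr}
Let $N\ge2$ and $p=i\sqrt{N-1}$. Then $\Gamma_N(0)=0$ and
\begin{equation}\label{mel}
\Gamma_N'(0)=(-1)^{N+1}\frac{4\sqrt2\,N^2}{3(p-1)^2}
\int_\R\cos\bigl(\sqrt{N-1}\,x\bigr)\sech^{N-1}x\,dx\ \neq0 .
\end{equation}
The function $\Gamma_N$ has only finitely many zeros among the regular points of
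$[0,\Omega_N)$.
\end{theorem}

The integral in \eqref{mel} is positive, because the Fourier transform of $\sech$ is positive,
and so are its convolution powers. For $N=2$ we get
$4|\Gamma_2'(0)|=32\pi\sqrt2/(3\cosh\frac\pi2)$. This is the constant found in \cite{M2}, the
factor $4$ being due to normalization.

We define
\begin{equation}\label{defE}
\cE=\bigcup_{N\ge2}\Bigl(\{\Omega_N\}\cup
\{\omega\in(\Omega_{N-1},\Omega_N):\Gamma_N(\omega)=0\}\Bigr).
\end{equation}
By Theorem~\ref{fgr}, $\cE\cap(0,L]$ is finite for every $L$.

\subsection{Proof of Theorem~\ref{fgr}}

\emph{Step 1: the solution at $\omega=0$.} For $|z|<1$ put
\[
w=1-z^2,\qquad r=\frac1{\cosh x+z},\qquad q=z+wr,\qquad T=r\sinh x,\qquad\rho=qr.
\]
Direct computation gives
\begin{equation}\label{ids}
\begin{gathered}
r'=-Tr,\qquad q'=-T(q-z),\qquad T'=\rho,\qquad T^2=1-zr-\rho,\\
Dr=-zr^2,\qquad Dq=zT^2,\qquad DT=-zrT .
\end{gathered}
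\end{equation}
Hence $r''=r(1-zr-2\rho)$ and $q''=(q-z)(1-zr-2\rho)$, and so
\[
(-\partial^2+1-D)q=2\rho q,\qquad(-\partial^2+1+D)r=2\rho r .
\]
Thus $\sqrt2(q,r)$ solves \eqref{hol} at $\omega=0$. Its Taylor coefficients of order $0$ and
$1$ are $U_0$ and $U_1$. Those of order $n\ge2$ are $O(e^{-|x|})$ together with their
derivatives, so they satisfy \eqref{Un}. By uniqueness they equal $U_n$. In particular $u_N$
decays, and $\Gamma_N(0)=0$ by \eqref{tail}.

\emph{Step 2: a Green identity.} In this step a dot denotes $\partial_\omega$ at $\omega=0$.
Since $\lambda'(0)=0$, differentiating \eqref{hol} gives, modulo $z^{N+1}$,
\begin{equation}\label{lin}
\begin{aligned}
(-\partial^2+1-D-4\rho)\dot u-2q^2\dot v&=4\sqrt2\,\rho^2q,\\
(-\partial^2+1+D-4\rho)\dot v-2r^2\dot u&=4\sqrt2\,\rho^2r .
\end{aligned}
\end{equation}
Put $\xi_1=q+zT/p$ and $\xi_2=p+T-zr/p$. Using \eqref{ids} and comparing powers of $p$, one
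checks that
\begin{align*}
\xi_1'&=p\xi_1-q\xi_2,& D\xi_1&=(1-p^2-\rho)\xi_1+(q'+pq)\xi_2,\\
\xi_2'&=r\xi_1,& D\xi_2&=(r'-pr)\xi_1+\rho\xi_2 .
\end{align*}
Let $a=e^{-px}\xi_2^2$ and $b=-e^{-px}\xi_1^2$. The left column gives
\begin{align*}
a''&=e^{-px}\bigl[(p^2-2\rho)\xi_2^2+2(r'-pr)\xi_1\xi_2+2r^2\xi_1^2\bigr],\\
-b''&=e^{-px}\bigl[(p^2-2\rho)\xi_1^2-2(q'+pq)\xi_1\xi_2+2q^2\xi_2^2\bigr].
\end{align*}
With the right column and $p^2=1-N$, we obtain
\[
(-\partial^2+1-N+D-4\rho)a=2r^2b,\qquad(-\partial^2+1+N-D-4\rho)b=2q^2a .
\]
Multiply the two equations in \eqref{lin} by $a$ and $b$, add, and take the coefficient of
$z^N$. Since $D$ is a derivation and $[z^N]D=N[z^N]$,
\begin{equation}\label{green}
4\sqrt2\,[z^N]\rho^2(qa+rb)=\partial_x\,[z^N]\bigl(a'\dot u-a\dot u'+b'\dot v-b\dot v'\bigr).
\end{equation}
We have $\dot u_n=O(e^{|x|/4})$ and $\dot v_n=O(e^{-|x|/4})$. By \eqref{lin}, the same bounds
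hold for their $x$-derivatives. The Taylor coefficients of $b$ and $b'$ are bounded. Those of
$a$ and $a'$ of positive order are $O(e^{-|x|})$. So the only boundary term at infinity in
\eqref{green} is $a_0'\dot u_N-a_0\dot u_N'$, where $a_0=e^{-px}(p+\tanh x)^2$.

At $\omega=0$ we have $\kappa_N=p$ and $\dot\kappa_N=0$. By \eqref{tail} and evenness,
$\dot u_N=\frac{\Gamma_N'(0)}{2p}e^{-p|x|}+O(e^{-|x|/4})$, and this expansion can be
differentiated in $x$. So the boundary term tends to $0$ at $+\infty$ and to
$-(p-1)^2\Gamma_N'(0)$ at $-\infty$. Therefore
\[
(p-1)^2\Gamma_N'(0)=4\sqrt2\,[z^N]\int\rho^2(qa+rb)\,dx .
\]
Next, $qa+rb=-(e^{-px}\xi_1\xi_2)'$. By \eqref{ids}, $\xi_1\xi_2=ph-h'$, where
\[
h=z(1+p^{-2})+\frac{2z}pT+\Bigl(w+\frac{z^2}{N-1}\Bigr)r .
\]
So $qa+rb=(e^{-px}h)''$. Write $\langle F\rangle=\int e^{-px}F\,dx$. Two integrations by parts
give
\begin{equation}\label{mel2}
(p-1)^2\Gamma_N'(0)=-4\sqrt2\,[z^N]\Bigl(I_1+wI_2+\frac{z^2}{N-1}I_2\Bigr),
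\end{equation}
where
\[
I_1=-z\bigl\langle(1+p^{-2}+2T/p)(\rho^2)''\bigr\rangle,\qquad
I_2=-\bigl\langle r(\rho^2)''\bigr\rangle .
\]

\emph{Step 3: reduction of the integrals.} Let $J_m=\langle r^m\rangle$ for $m\ge1$. For
decaying $F$ we have $\langle F'\rangle=p\langle F\rangle$, so
$\langle Tr^m\rangle=-\frac pmJ_m$. By \eqref{ids},
\[
(r^m)''=m^2r^m-m(2m+1)zr^{m+1}-m(m+1)wr^{m+2}.
\]
Hence
\begin{equation}\label{rec}
m(m+1)wJ_{m+2}=(m^2+N-1)J_m-m(2m+1)zJ_{m+1}.
\end{equation}
Recall that $\rho=zr+wr^2$. From $T(\rho^2)''=(T\rho^2)''-\frac53(\rho^3)'$ we get
\[
I_1=z\Bigl(-z^2J_2+\tfrac{2(N-4)}3zwJ_3+\tfrac{N-3}2w^2J_4+\tfrac{10}3\langle\rho^3\rangle\Bigr).
\]
Applying \eqref{rec} with $m=4,3,2$ in turn gives
\[
\langle\rho^3\rangle=\tfrac{N+15}{20}w^2J_4+\tfrac{N+8}{10}zwJ_3
+\tfrac{3(N+3)}{20}z^2J_2-\tfrac12z^3J_3 .
\]
Therefore
\begin{equation}\label{I1}
I_1=\tfrac{N+1}2z^3J_2+Nz^2wJ_3+\tfrac{2N+3}3zw^2J_4-\tfrac53z^4J_3 .
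\end{equation}
The formula for $(r^m)''$ and \eqref{rec} also give
$-\langle r(r^m)''\rangle=\frac m{m+2}(NJ_{m+1}-zJ_{m+2})$. So
\[
I_2=\tfrac12z^2(NJ_3-zJ_4)+\tfrac65zw(NJ_4-zJ_5)+\tfrac23w^2(NJ_5-zJ_6).
\]
By \eqref{rec} with $m=4,3$,
\begin{equation}\label{I2}
I_2=\tfrac N2z^2J_3+\tfrac{N(N+8)}{18}wJ_3-\tfrac12zJ_4 .
\end{equation}

\emph{Step 4: the coefficient of $z^N$.} We have $J_1=\sum_jt_jz^j$ with
$t_j=(-1)^j\langle\sech^{j+1}\rangle$. Taking $z=0$ and $m=N-1$ in \eqref{rec} shows that
$t_N=t_{N-2}$. Call this number $t$. Since $J_{m+1}=(-\partial_z)^mJ_1/m!$,
\[
[z^N]\,z^mJ_{m+1}=(-1)^m\tbinom Nm\,t,\qquad
[z^N]\,z^{m+2}J_{m+1}=(-1)^m\tbinom{N-2}m\,t .
\]
Together with $2wJ_3=NJ_1-3zJ_2$ and $6wJ_4=(N+3)J_2-10zJ_3$, this gives the following values
of $[z^N]F/t$:
\[
\renewcommand{\arraystretch}{1.5}
\begin{array}{c|c|c|c|c|c|c}
z^3J_2&z^2wJ_3&z^4J_3&w^2J_3&z^3J_4&zwJ_4&zw^2J_4\\ \hline
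2-N&2N-3&\frac{(N-2)(N-3)}2&3&-\frac{N(N-1)(N-2)}6&-\frac{N(3N-1)}3&\frac{12-11N}3
\end{array}
\]
Substituting in \eqref{I1} and \eqref{I2},
\[
[z^N]I_1=\frac{N(6-16N)}9t,\quad
[z^N]wI_2=\frac{N(15N-3)}9t,\quad
[z^N]\frac{z^2I_2}{N-1}=\frac{N(4N-3)}9t .
\]
The sum is $N^2t/3$. With \eqref{mel2}, this proves \eqref{mel}.

\emph{Step 5: continuation across the thresholds.} Let $2\le l\le N$, and write
$\omega=\Omega_l+s^2$ with $s$ small and complex. Since $\lambda'(\Omega_l)<0$, we have
$1-l\lambda=s^2k(s^2)^2$, where $k$ is analytic, and positive on the real axis near $0$. The
analytic function $sk(s^2)$ equals $\kappa_l$ both for $s>0$ and for $s\in i(0,\infty)$. The
other $\kappa_n$ are analytic in $s$ and nonzero. For small $s$ we have $\Re\kappa_n>-\nu$ for
all $n$, and $|\Re\kappa_N|<\nu$. By (F3) and induction on $n$, the $U_n$ and $\Gamma_N$ are
meromorphic in $s$ near $0$.

So every point of $[0,\Omega_N]$, regular or not, has a neighbourhood in $[0,\Omega_N]$ in which
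either $\Gamma_N$ vanishes at all regular points, or $\Gamma_N$ has finitely many zeros. These
two alternatives define disjoint relatively open sets. The second holds at $0$, by \eqref{mel}.
By connectedness it holds everywhere, and compactness finishes the proof. \qed

\section{A resolvent estimate and a refined profile}\label{s:prep}

From now on we fix $\omega_0\notin\cE$, and $N$ with $\omega_0\in(\Omega_{N-1},\Omega_N)$. The
objects $Q,\lambda,\cL,U_n,F_N,g$ and $\Gamma_N\ne0$ are taken at $\omega_0$, and constants may
depend on $\omega_0$. Note that $F_N$ is real, because $\kappa_n$ is real for $n<N$.

Replacing $\psi(t,x)$ by $\omega_0^{-1/2}\psi(t/\omega_0,x/\sqrt{\omega_0})$, we study
\[
i\psi_t+\psi_{xx}+f(\psi)=0,\qquad f(\psi)=|\psi|^2\psi+\omega_0|\psi|^4\psi .
\]
The soliton of frequency $\mu$ is $\varphi_\mu(x)=\sqrt\mu\,Q_{\omega_0\mu}(\sqrt\mu\,x)$, and
$\varphi_1=Q$. Its mass
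$\cM(\varphi_\mu)=\sqrt{3/\omega_0}\,\arctan(4\sqrt{\omega_0\mu/3})$ has positive derivative in
$\mu$.

Write $\langle u,v\rangle=\Re\int u\bar v$, $\vec u=(u,\bar u)$ and
$Lu=L_+\Re u+iL_-\Im u$. Then $\overrightarrow{Lu}=\cL(0)\vec u$. Put
\[
e_1=iQ,\quad e_2=-Q',\quad e_3=\partial_\mu\varphi_\mu|_{\mu=1},\quad e_4=ixQ,\quad
e_5=u_1+v_1,\quad e_6=i(u_1-v_1).
\]
These satisfy
\begin{equation}\label{Le}
Le_1=Le_2=0,\quad Le_3=ie_1,\quad Le_4=2ie_2,\quad Le_5=-i\lambda e_6,\quad Le_6=i\lambda e_5 .
\end{equation}
By parity, \eqref{Le} and the symmetry of $L$, the number $\langle ie_j,e_k\rangle$ vanishes
unless $\{j,k\}$ is $\{1,3\}$, $\{2,4\}$ or $\{5,6\}$. In these cases it equals, up to sign,
$\frac12\partial_\mu\cM(\varphi_\mu)|_{\mu=1}$, $\frac12\cM(Q)$ and $\int(u_1^2-v_1^2)$. So the
matrix $(\langle ie_j,e_k\rangle)$ is invertible.

Let $[U,\tilde U]=\int\sigma_3U\cdot\tilde U$, and let $\mathcal D$ be the complex span of the
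$\vec e_j$. Each $e_j$ is real or purely imaginary. Hence $\sigma_1\vec e_j=\pm\vec e_j$ and
$[\vec u,\vec e_j]=\pm2i\langle iu,e_j\rangle$, with signs depending only on $j$. In particular
$[\cdot,\cdot]$ is nondegenerate on $\mathcal D$.

By \eqref{Le}, $\sigma_3\cL(0)$ preserves $\mathcal D$, with eigenvalues $0,\pm\lambda$. So each
$\vec e_j$ has the form $\sigma_3\cL(N\lambda)U$ with $U\in\mathcal D$. By \eqref{gdef},
\begin{equation}\label{gorth}
[\vec e_j,g]=0,\qquad1\le j\le6.
\end{equation}

\begin{lemma}\label{res}
Let $0<c<1$. For all $\tau\in\R$ and all compactly supported $U\in H^2(\R;\C^2)$,
\[
\|e^{-c|x|}U\|_2\le C\Bigl(\|\cL(\tau)U\|_1+\sum_j|[U,\vec e_j]|\Bigr),
\]
where $C$ does not depend on $\tau$ or on the support of $U$.
\end{lemma}

\begin{proof}
Since $\sigma_1\cL(\tau)\sigma_1=\cL(-\tau)$, we may assume $\tau\ge0$. Suppose the estimate
fails. Then there are $\tau_n\ge0$ and compactly supported $W_n$ with
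$\|e^{-c|x|}W_n\|_2=1$, $\|\cL(\tau_n)W_n\|_1\to0$ and $[W_n,\vec e_j]\to0$. The functions
$G_n=\cL(\tau_n)W_n+\cV W_n$ are bounded in $L^1$.

Each component $w$ of $W_n$ satisfies $(-\partial^2+\kappa^2)w=h$. Here $h$ is the corresponding
component of $G_n$, $\kappa^2=1\mp\tau_n$, and $\Re\kappa\ge0$. Since $w$ has compact support,
\begin{equation}\label{conv}
2\kappa w=e^{-\kappa|\cdot|}*h,\qquad 2w'=-(\sgn(\cdot)e^{-\kappa|\cdot|})*h .
\end{equation}
These identities also hold for $\kappa=0$, and for both signs of $\kappa$ when $\kappa$ is
imaginary.

If $\tau_n\to\infty$ along a subsequence, \eqref{conv} gives $\|W_n\|_\infty\to0$, which is
impossible. So we may assume $\tau_n\to\tau$. By \eqref{conv}, $W_n'$ is bounded in $L^\infty$,
and hence $|W_n|\lesssim1+|x|$. A subsequence converges locally uniformly to some $W$, with
\[
\|e^{-c|x|}W\|_2=1,\qquad\cL(\tau)W=0,\qquad[W,\vec e_j]=0 .
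\]
Moreover $G_n\to G=\cV W$ in $L^1$, so \eqref{conv} passes to the limit. The function $G$
decays exponentially. Hence so does each component of $W$ for which $\kappa>0$.

If $\tau>1$, add the first identity in \eqref{conv} for $\kappa$ and for $-\kappa$. This gives
$\int e^{\pm\kappa x}G^{(1)}=0$. Then $W\in L^2$, contradicting Theorem~\ref{spec}(a).

If $\tau=1$, the first identity gives $\int G^{(1)}=0$. By the second, $(W^{(1)})'$ decays
exponentially. So $W$ is bounded, contradicting Theorem~\ref{spec}(b).

If $\tau<1$, then $W\in L^2$, so $\tau\in\{0,\lambda\}$. Since $\ker L_+=\C Q'$ and
$\ker L_-=\C Q$, we have $W\in\mathcal D$ in both cases. Nondegeneracy gives $W=0$, a
contradiction.
\end{proof}

\begin{lemma}\label{prof}
For $\mu$ near $1$ there exist
\[
\Phi=\sum_{j+k\le N}z^j\bar z^k\varphi_{jk}(\mu,x),\qquad
\Lambda=\sum_{2l+1\le N}\lambda_l(\mu)|z|^{2l}
\]
with the following properties. The $\lambda_l$ are real and smooth, and
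$\lambda_0(1)=\lambda$. The $\varphi_{jk}$ are real and even, and they are smooth in $\mu$ with
values in $\sech(c'x)H^2$ for some $c'>0$. We have $\varphi_{00}=\varphi_\mu$, and
$(\varphi_{10},\varphi_{01})=U_1$ at $\mu=1$. For $|z|\le1$, the residual
\[
\mathrm{Res}=\Lambda(z\partial_z-\bar z\partial_{\bar z})\Phi+\Phi_{xx}-\mu\Phi+f(\Phi)
\]
satisfies
\[
\mathrm{Res}=z^NF_N^{(1)}+\bar z^NF_N^{(2)}+O\bigl((|z|+|\mu-1|)|z|^Ne^{-c'|x|}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\cL_\mu(\tau)=-\partial^2+\mu-\tau\sigma_3-\cV_\mu$, where $\cV_\mu$ is $\cV$ with $Q$
replaced by $\varphi_\mu$. By scaling, Theorem~\ref{spec} applies to it, with internal
eigenvalue $\lambda_0=\mu\lambda(\omega_0\mu)$. Let $\xi=(\varphi_{10},\varphi_{01})$ be the
rescaled internal mode. By \eqref{U1int}, it is smooth in $\mu$ in an exponentially weighted
space. The terms of $\mathrm{Res}$ of degree $0$ and $1$ in $(z,\bar z)$ vanish.

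Put $\varphi_{N0}=\varphi_{0N}=0$. We define the other coefficients by induction on
$j+k\in[2,N]$. Let $j\ge k$ and $(j,k)\neq(N,0)$. The coefficients of $z^j\bar z^k$ and
$z^k\bar z^j$ in $\mathrm{Res}$ vanish if and only if
\begin{equation}\label{jk}
\cL_\mu((j-k)\lambda_0)(\varphi_{jk},\varphi_{kj})=G_{jk}+\mathbf 1_{j=k+1}\,\lambda_k\sigma_3\xi .
\end{equation}
Here $G_{jk}$ is a real polynomial in quantities that are already defined. Since $j-k\le N-1$,
we have $(j-k)\lambda_0<\mu$. So the operator in \eqref{jk} is self-adjoint and Fredholm. There
are three cases.
\begin{itemize}
\item If $j-k\ge2$, it is invertible by Theorem~\ref{spec}(b).
\item If $j=k$, then \eqref{jk} is a scalar equation. At $\mu=1$ its operator is $L_+$, which is
invertible on even functions.
\item If $j=k+1$, the kernel is spanned by $\xi$, and $[\xi,\xi]\ne0$. So the map
$(U,\ell)\mapsto(\cL_\mu(\lambda_0)U-\ell\sigma_3\xi,\int U\cdot\xi)$ is invertible. This
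determines $\lambda_k$ and a solution orthogonal to $\xi$.
\end{itemize}
Conjugation by $\cosh(c'x)$ changes these isomorphisms by $O(c')$. For small $c'$ they remain
invertible, which gives the decay and the smoothness in $\mu$.

Now let $\mu=1$ and keep only the pure powers of $z$ and of $\bar z$. Then \eqref{jk} becomes
$\cL(n\lambda)(\varphi_{n0},\varphi_{0n})=F_n$. By induction and uniqueness,
$(\varphi_{n0},\varphi_{0n})=U_n$ for $n<N$. So the coefficients of $z^N$ and $\bar z^N$ in
$\mathrm{Res}$ are the two components of $F_N$. All other remaining terms have degree at least
$N+1$.
\end{proof}

Fix $c\in(0,\frac13)$ with $3c<c'$, so small that $F_N$, the $e_j$ and their derivatives are
$O(e^{-3c|x|})$.

\section{Proof of Theorem~\ref{main}}\label{s:dyn}

We use a large constant $A\ge2/c$, fixed at the end, and $0<\eps\le A^{-2}$. Implicit constants
do not depend on $A$, $\eps$ or time.

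\subsection{Modulation}

Put $\Psi=e^{i\beta x}\Phi(\mu,z;x)$. If $\delta$ is small enough, then for all $t\ge0$ we can
write
\[
\psi(t,x+y)=e^{i\gamma}(\Psi+\eta)(t,x),\qquad\langle i\eta,e_k\rangle=0\quad(1\le k\le6),
\]
with $C^1$ functions $\gamma,y,\mu,\beta,z$ of $t$, and
\[
|\mu-1|+|\beta|+|z|+\|\eta\|_{H^1}\le\eps .
\]
This follows from (F1) and the implicit function theorem. Indeed, at $\psi=Q$ the derivatives of
$\eta$ with respect to $(\gamma,y,\mu,\beta,\Re z,\Im z)$ are $-e_1,\dots,-e_6$, and the matrix
$(\langle ie_j,e_k\rangle)$ is invertible. The parameters are $C^1$ because
$\psi\in C(H^1)\cap C^1(H^{-1})$. For even $\psi$ we can take $y=\beta=0$, since the conditions
with $k=2,4$ then hold by parity.

Let $(E_j)=(i\Psi,-\Psi_x,\partial_\mu\Psi,\partial_\beta\Psi,\partial_{\Re z}\Psi,
\partial_{\Im z}\Psi)$. Then $|E_j-e_j|\lesssim\eps e^{-3c|x|}$. Define $m\in\R^6$ by
\[
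m_1=\dot\gamma-\mu-\beta^2,\quad m_2=\dot y-2\beta,\quad m_3=\dot\mu,\quad m_4=\dot\beta,\quad
m_5+im_6=\dot z+i\Lambda z,
\]
and put
\[
\sY=\|e^{-c|x|}\eta\|_2,\qquad\sZ=|z|^N .
\]
Substituting the decomposition into the equation gives
\begin{equation}\label{eq1}
\begin{gathered}
i\eta_t+\eta_{xx}-\dot\gamma\eta-i\dot y\eta_x+f(\eta)=\cS,\\
\cS=f(\Psi)+f(\eta)-f(\Psi+\eta)-e^{i\beta x}\mathrm{Res}-i\sum_jm_jE_j .
\end{gathered}
\end{equation}
By Lemma~\ref{prof}, the same equation can be written as
\begin{equation}\label{eq2}
i\eta_t=L\eta-\Bigl(z^NF_N^{(1)}+\bar z^NF_N^{(2)}+i\sum_jm_je_j\Bigr)+\cN,
\end{equation}
where
\[
|\cN-i\dot y\eta_x|\lesssim(\eps+|m|)|\eta|+\eps(\sZ+|m|)e^{-3c|x|},\qquad
|\dot y|\lesssim\eps+|m| .
\]
Pair \eqref{eq2} with $e_k$. We have $\langle i\eta_t,e_k\rangle=0$, and
$\langle L\eta,e_k\rangle=0$ by \eqref{Le}. Integrating by parts in the term
$i\dot y\eta_x$, we get $|m|\lesssim\sZ+(\eps+|m|)\sY+\eps|m|$. Hence
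\begin{equation}\label{mod}
|m|\lesssim\sZ+\eps\sY .
\end{equation}
Since $|f(\Psi+\eta)-f(\Psi)-f(\eta)|\lesssim|\Psi||\eta|$, it follows that
\begin{equation}\label{SN}
|\cS|\lesssim(|\eta|+\sY+\sZ)e^{-3c|x|},\qquad
|\cN|\lesssim\eps\bigl(|\eta|+|\eta_x|+(\sY+\sZ)e^{-3c|x|}\bigr).
\end{equation}

\subsection{A virial estimate in the moving frame}

The virial functional has to be adapted to the velocity of the soliton, but we do not know that
$\dot\beta$ is integrable in time. We therefore use
\[
\tilde\beta=\frac{\cP(\psi)-\cP(\eta)}{\cM(\psi)-\cM(\eta)},
\]
whose derivative is quadratic. Since $\Phi$ is even, $\cP(\Psi)=\beta\cM(\Psi)$. So
\begin{equation}\label{bt}
\cM(\psi)-\cM(\eta)=\cM(\Psi)+O(\sY),\qquad\cP(\psi)-\cP(\eta)=\beta\cM(\Psi)+O(\sY).
\end{equation}
Thus $|\tilde\beta-\beta|\lesssim\sY$, $|\tilde\beta|\lesssim\eps$ and
$|\dot y-2\tilde\beta|\lesssim\sY+\sZ$. Set
\[
\zeta=(\cosh x)^{-1/A},\qquad\Theta=\int_0^x\zeta^2,\qquad h=\zeta e^{-i\tilde\beta x}\eta,
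\qquad\sX=\|h_x\|_2,\qquad\sW=\sX+\sY+\sZ .
\]
We have $e^{-|x|/A}\le\zeta\le2e^{-|x|/A}$, $|\zeta'|\le\zeta/A$ and
$|\Theta|\lesssim\min(|x|,A)$. Comparing $h(x)$ with its mean on $[0,1]$ gives
\[
|\eta|\lesssim e^{|x|/A}\bigl(\sY+(1+|x|)^{1/2}\sX\bigr),\qquad
|\eta_x|\lesssim e^{|x|/A}|h_x|+A^{-1}|\eta| .
\]
Consequently
\begin{equation}\label{norms}
\begin{gathered}
\|e^{-c|x|}\eta_x\|_2+\|\eta_x\|_{L^2(|x|\le2A)}+A^{-1}\|\eta\|_{L^2(|x|\le2A)}\lesssim\sX+\sY,\\
\|e^{-c|x|}\eta\|_{L^2(|x|\ge A)}\lesssim A^{-1}(\sX+\sY).
\end{gathered}
\end{equation}
Fix $T\ge2$, and write $\|\cdot\|_T$ for the norm of $L^2(0,T)$.

\begin{lemma}\label{vir}
We have $|\frac d{dt}\cM(\eta)|+|\frac d{dt}\cP(\eta)|\lesssim(\sY+\sZ)(\sX+\sY)$. For $A$ large,
\[
\|\sX\|_T^2\lesssim A\eps^2+\|\sY\|_T^2+\|\sZ\|_T^2 .
\]
\end{lemma}

\begin{proof}
Let $n=|\eta|^2$, $j=\Im(\bar\eta\eta_x)$ and $G=\frac12n^2+\frac23\omega_0n^3$. By \eqref{eq1},
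\begin{align*}
n_t&=\partial_x(\dot yn-2j)+2\Im(\bar\eta\cS),\\
j_t&=\partial_x\bigl(\dot yj-2|\eta_x|^2+\tfrac12n_{xx}+G\bigr)
+\Re(\bar\cS\eta_x-\bar\eta\cS_x).
\end{align*}
These identities can be integrated against bounded smooth weights with bounded derivatives. To
justify this, mollify \eqref{eq1} in $x$ and use that $f(\eta)$ and $\cS$ belong to $C(H^1)$.
By \eqref{SN} and \eqref{norms},
\begin{equation}\label{src}
\int(1+|x|)|\cS|(|\eta|+|\eta_x|)\lesssim(\sY+\sZ)(\sX+\sY).
\end{equation}
This gives the first claim. By conservation of $\cM(\psi)$ and $\cP(\psi)$, it also gives
$|\frac d{dt}\tilde\beta|\lesssim(\sY+\sZ)(\sX+\sY)$.

Let $\mathcal I=\int\Theta(j-\tilde\beta n)$, so that $|\mathcal I|\lesssim A\eps^2$. We use the
identities
\begin{gather*}
2|\eta_x|^2-(\dot y+2\tilde\beta)j+\tilde\beta\dot yn
=2|(e^{-i\tilde\beta x}\eta)_x|^2-(\dot y-2\tilde\beta)(j-\tilde\beta n),\\
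2\int\zeta^2|(e^{-i\tilde\beta x}\eta)_x|^2-\tfrac12\int(\zeta^2)''n=2\sX^2+\int(\ln\zeta)''|h|^2,
\end{gather*}
and $\zeta^2(j-\tilde\beta n)=\Im(\bar hh_x)$. They yield
\begin{align*}
\dot{\mathcal I}={}&2\sX^2-\frac1A\int|h|^2\sech^2x-\int\zeta^2G
-(\dot y-2\tilde\beta)\Im\int\bar hh_x-\frac{d\tilde\beta}{dt}\int\Theta n\\
&+\Re\int\bar\cS(2\Theta\eta_x+\zeta^2\eta)-2\tilde\beta\,\Im\int\Theta\bar\eta\cS .
\end{align*}
The second term is $O(\sY^2)$. The last four terms are $O((\sY+\sZ)(\sX+\sY))$, by \eqref{src},
$\|h\|_2\le\eps$ and $A\eps^2\le1$.

For the third term we argue as in \cite{KMM}. Let $K=\int e^{2|x|/A}|h|^4$. Integrating by parts
on each half-line,
\[
K\le2A\int e^{2|x|/A}|h|^3|h_x|\le4A\|\eta\|_\infty K^{1/2}\sX .
\]
So $\int\zeta^2G\lesssim K\lesssim A^2\eps^2\sX^2\le A^{-2}\sX^2$. For $A$ large we obtain
$\dot{\mathcal I}\ge\sX^2-C(\sY^2+\sZ^2)$. Integrating over $[0,T]$ finishes the proof.
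\end{proof}

\subsection{Local decay and damping}

Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=1$ on $[-1,1]$ and support in $[-2,2]$. Put
$\chi_A=\chi(\cdot/A)$ and $\eta_A=\chi_A\eta$. By \eqref{eq2},
\begin{equation}\label{eq3}
i\sigma_3\partial_t\vec\eta_A=\cL(0)\vec\eta_A
-\chi_A\Bigl(z^NF_N+\bar z^N\sigma_1F_N+i\sum_jm_j\sigma_3\vec e_j\Bigr)+\vec\cN_A,
\end{equation}
where $\cN_A=\chi_A\cN+2\chi_A'\eta_x+\chi_A''\eta$ is supported in $[-2A,2A]$. By \eqref{SN},
\eqref{norms} and $\eps\le A^{-2}$,
\begin{equation}\label{NA}
\|\cN_A\|_2\lesssim(\eps A+A^{-1})\sW\lesssim A^{-1}\sW .
\end{equation}

\begin{lemma}\label{smooth}
$\|\sY\|_T^2\lesssim A\eps^2+\|\sZ\|_T^2+A^{-1}\|\sW\|_T^2$.
\end{lemma}

\begin{proof}
Let $\vartheta(t)=\max(0,\min(t,T-t,1))$ and $U(\tau)=\int e^{i\tau t}\vartheta\,\vec\eta_A\,dt$.
Write \eqref{eq3} as $i\sigma_3\partial_t\vec\eta_A=\cL(0)\vec\eta_A+H$. Then
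\[
\cL(\tau)U(\tau)=-\int e^{i\tau t}\bigl(\vartheta H+i\dot\vartheta\,\sigma_3\vec\eta_A\bigr)dt .
\]
In particular $U(\tau)\in H^2$, and it has compact support. We apply Minkowski's inequality, then
Plancherel's theorem in $t$, then Cauchy--Schwarz on $[-2A,2A]$ for the terms containing
$\cN_A$ and $\eta_A$. With \eqref{mod} and \eqref{NA}, this gives
\[
\|\cL(\tau)U(\tau)\|_{L^2_\tau L^1_x}
\lesssim\|\vartheta H\|_{L^1_xL^2_t}+\|\dot\vartheta\,\eta_A\|_{L^1_xL^2_t}
\lesssim\|\sZ\|_T+A^{-1/2}\|\sW\|_T+A^{1/2}\eps .
\]
By the orthogonality conditions and \eqref{norms},
$|[\vec\eta_A,\vec e_j]|=2|\langle i(1-\chi_A)\eta,e_j\rangle|\lesssim A^{-1}\sW$. So
Lemma~\ref{res} and Plancherel's theorem give
\[
\|\vartheta e^{-c|x|}\eta_A\|_{L^2_tL^2_x}\lesssim\|\sZ\|_T+A^{-1/2}\|\sW\|_T+A^{1/2}\eps .
\]
Removing $\vartheta$ costs $O(\eps)$. Removing $\chi_A$ costs $O(A^{-1}\|\sW\|_T)$, by
\eqref{norms}.
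\end{proof}

\begin{lemma}\label{damp}
$\|\sZ\|_T^2\lesssim\eps^2+A^{-1/2}\|\sW\|_T^2$.
\end{lemma}

\begin{proof}
Let $\mathcal K=[\vec\eta_A,g]$ and $\tilde\Gamma=\int g\cdot\sigma_1F_N$. Since $g$ is bounded,
$|\mathcal K|\lesssim\min(A^{1/2}\eps,A^{3/2}\sW)$. Pair \eqref{eq3} with $g$. By \eqref{NA}, the
term $\vec\cN_A$ contributes $O(A^{-1/2}\sW)$. Replacing $\chi_A$ by $1$ in the middle term costs
$O(e^{-cA}\sW)$. By \eqref{gdef} and \eqref{gorth},
\[
i\dot{\mathcal K}=N\lambda\mathcal K-\Gamma_Nz^N-\tilde\Gamma\bar z^N+O(A^{-1/2}\sW).
\]
Since $|\Lambda-\lambda|\lesssim\eps$ and $N\ge2$, \eqref{mod} gives
$i\frac d{dt}\bar z^N=-N\lambda\bar z^N+O(\eps\sW)$. Set
\[
\mathcal J=\bar z^N\mathcal K-\frac{\tilde\Gamma}{2N\lambda}\bar z^{2N}.
\]
Then $|\mathcal J|\lesssim\eps^2$ and
\[
i\dot{\mathcal J}=-\Gamma_N\sZ^2+O\bigl((A^{-1/2}+\eps A^{3/2})\sW^2\bigr).
\]
Integrate over $[0,T]$, and use $\eps A^{3/2}\le A^{-1/2}$ and $\Gamma_N\ne0$.
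\end{proof}

\subsection{Conclusion}

Lemmas~\ref{vir}, \ref{smooth} and~\ref{damp} give
$\|\sW\|_T^2\lesssim A\eps^2+A^{-1/2}\|\sW\|_T^2$, and $\|\sW\|_T$ is finite. We fix $A$ large,
then $\eps\le A^{-2}$ small in terms of $\eps_0$, and then $\delta$. Letting $T\to\infty$,
\[
\int_0^\infty(\sX^2+\sY^2+|z|^{2N})\,dt\lesssim A\eps^2 .
\]
The function $\dot z$ is bounded. So is $\frac d{dt}\sY^2$, since $\eta$ is bounded in $H^1$ and
$\eta_t$ is bounded in $H^{-1}$. Hence $z\to0$ and $\sY\to0$. By the $H^1$ bound, $\eta\to0$
uniformly on compact sets.

By Lemma~\ref{vir}, $\cM(\eta)$ and $\cP(\eta)$ have integrable derivatives, so they converge.
By \eqref{bt}, $\cM(\Psi)$ converges and $\beta$ has a limit $\beta_\infty$. Since $z\to0$,
$\cM(\varphi_\mu)$ converges. This mass is strictly increasing in $\mu$, so $\mu$ has a limit
$\mu_\infty$. Therefore
\[
e^{-i\gamma}\psi(t,x+y)\to e^{i\beta_\infty x}\varphi_{\mu_\infty}(x)
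\quad\text{uniformly on compact sets},\qquad|\mu_\infty-1|+|\beta_\infty|\le\eps .
\]
By \eqref{mod}, $m\to0$. So $\dot\gamma\to\mu_\infty+\beta_\infty^2$ and
$\dot y\to2\beta_\infty$. Undoing the scaling proves Theorem~\ref{main}, with
$\omega_+=\omega_0\mu_\infty$ and $\beta_+=\sqrt{\omega_0}\,\beta_\infty$. \qed

\begin{thebibliography}{99}\small
\bibitem{BMW} B. Birnir, H. McKean, A. Weinstein, The rigidity of sine-Gordon breathers,
\emph{Comm. Pure Appl. Math.} 47 (1994).
\bibitem{Ca} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10,
AMS, 2003.
\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, T.-P. Tsai, Spectra of linearized
operators for NLS solitary waves, \emph{SIAM J. Math. Anal.} 39 (2007/08).
\bibitem{CG} C. Collot, P. Germain, Asymptotic stability of solitary waves for one dimensional
nonlinear Schr\"odinger equations, arXiv:2306.03668.
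\bibitem{CM0} S. Cuccagna, M. Maeda, Revisiting asymptotic stability of solitons of nonlinear
Schr\"odinger equations via refined profile method, arXiv:2111.02681.
\bibitem{CM1} S. Cuccagna, M. Maeda, The asymptotic stability on the line of ground states of
the pure power NLS with $0<|p-3|\ll1$, arXiv:2404.14287.
\bibitem{CM2} S. Cuccagna, M. Maeda, On the asymptotic stability of ground states of the pure
power NLS on the line at 3rd and 4th order Fermi Golden Rule, arXiv:2405.11763.
\bibitem{De} J. Denzler, Nonpersistence of breather families for the perturbed sine Gordon
equation, \emph{Comm. Math. Phys.} 158 (1993).
\bibitem{Ka} D. J. Kaup, A perturbation expansion for the Zakharov--Shabat inverse scattering
transform, \emph{SIAM J. Appl. Math.} 31 (1976).
\bibitem{KM} M. Kowalczyk, Y. Martel, Kink dynamics under odd perturbations for $(1+1)$-scalar
field models with one internal mode, arXiv:2203.04143.
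\bibitem{KMM} M. Kowalczyk, Y. Martel, C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with
symmetry and in the absence of internal modes, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{Li} Y. Li, Asymptotic stability of solitary waves for the 1D focusing cubic
Schr\"odinger equation, arXiv:2510.17763.
\bibitem{M1} Y. Martel, Asymptotic stability of solitary waves for the 1D cubic-quintic
Schr\"odinger equation with no internal mode, \emph{Probab. Math. Phys.} 3 (2022), 839--867.
\bibitem{M2} Y. Martel, Asymptotic stability of small standing solitary waves of the
one-dimensional cubic-quintic Schr\"odinger equation, \emph{Invent. Math.} 237 (2024),
1253--1328; arXiv:2312.11016.
\bibitem{Oh} M. Ohta, Stability and instability of standing waves for one dimensional nonlinear
Schr\"odinger equations with double power nonlinearity, \emph{Kodai Math. J.} 18 (1995).
\bibitem{PKA} D. Pelinovsky, Y. Kivshar, V. Afanasjev, Internal modes of envelope solitons,
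\emph{Physica D} 116 (1998).
\bibitem{RS} M. Reed, B. Simon, \emph{Methods of Modern Mathematical Physics IV}, Academic Press,
1978.
\bibitem{Ri} G. Rialland, Asymptotic stability of solitons for near-cubic NLS equation with an
internal mode, arXiv:2404.13980.
\bibitem{We} M. I. Weinstein, Lyapunov stability of ground states of nonlinear dispersive
evolution equations, \emph{Comm. Pure Appl. Math.} 39 (1986).
\end{thebibliography}

\end{document}
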